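\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rb}{\bar\rho}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title[Slopes and the Tame Level]{The Gouv\^ea--Mazur Radius and the Spectral Halo\\ Are Not Uniform in the Tame Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
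In a fixed tame level, the $U_p$-slopes of modular forms are locally constant in the weight, and near the boundary of weight space they are proportional to the valuation of the weight. We prove that, for every prime $p\ge5$, neither property holds with a radius independent of the level. This gives a negative answer to the level aspect of a problem of Buzzard and Gee, both for the eigencurve and for classical forms with a fixed residual representation. It also disproves the halo radius proposed by Wan, Xiao and Zhang. The proofs rest on a density theorem: global deformation spaces of squarefree level approximate every hypersurface in a supersingular local deformation space.
\end{abstract}

\maketitle

\section{Introduction}

The theory of $p$-adic families of cusp forms began with Hida's theorem that the number of ordinary eigenforms in $S_k(\Gamma_0(Np))$, $k>2$, depends only on $k$ modulo $p-1$. Here $N$ is prime to $p$, and the modulus is the same for every $N$. The \textit{slope} of an eigenform is the $p$-adic valuation of its $U_p$-eigenvalue, so Hida's theorem concerns slope $0$. Gouv\^ea and Mazur \cite{GM} conjectured the following extension, with $M(n)=n$:
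\begin{align}
\text{if } k,k'\ge 2n+2 \text{ and } k\equiv k' \pmod{(p-1)p^{M(n)}}, \text{ the slopes $\le n$ in weights $k$ and $k'$ agree.}\label{GMst}
\end{align}
Coleman \cite{ColB} proved (\ref{GMst}) for some function $M$. His result is geometric: each point of slope at most $n$ on the eigencurve lies in a family of constant slope which is finite over a disc of radius $p^{-M(n)}$.

A second regularity appears near the boundary of weight space. Over an annulus $r\le|w|<1$, called the \textit{spectral halo}, the slopes in weight $w$ are
\begin{align}
\lambda_1v(w),\ \lambda_2v(w),\ \lambda_3v(w),\ \dots\label{halo}
\end{align}
for a sequence $\lambda_i\to\infty$ independent of $w$ \cite{BK,LWX,DY}.

In both statements the radius has been allowed to depend on $N$, and it has been asked whether this is necessary. We prove that it is.

\subsection{Slopes Over Small Discs}
Fix a prime $p\ge5$ and an embedding $\overline\Q\subset\overline\Q_p$, and normalize $v(p)=1$. By a \textit{classical weight} we mean a pair $\kappa=(k,\chi)$, in which $k\ge2$, $k\equiv2\pmod{p-1}$, and $\chi$ is a primitive Dirichlet character whose order and conductor are powers of $p$. We allow $\chi=1$. These weights lie on one component of weight space, the disc $|w|<1$, at the points
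\begin{align*}
w_\kappa:=\chi(1+p)(1+p)^{k-2}-1.
\end{align*}
All tame levels $N$ are prime to $p$. Our central result is the following.

\begin{theorem}\label{ThmDisc}
Let $\delta>0$, and let $D$ be a closed disc in weight space, of radius in $p^{\Q}$, which contains a classical weight. There is a squarefree $N$ such that infinitely many distinct slopes in $(0,\delta)$ occur above $D$ on the eigencurve of tame level $\Gamma_0(N)$.
\end{theorem}

\begin{corollary}\label{CorMain}
Let $p\ge5$.
\begin{enumerate}
\item For all $\delta>0$ and $m\ge1$, some eigencurve of squarefree tame level has a point of slope less than $\delta$ which lies in no family of constant slope over a disc of radius $p^{-m}$.
\item For every $r<1$, there is a squarefree tame level for which (\ref{halo}) fails on $r\le|w|<1$.
\end{enumerate}
\end{corollary}

The failure is already visible on classical forms. Let $\rb:G_\Q\to\GL_2(\F_p)$ be any representation such that
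\begin{enumerate}
\item[(H1)] $\rb$ is surjective, and its determinant is the mod $p$ cyclotomic character;
\item[(H2)] inertia at each prime $\ell\ne p$ acts unipotently;
\item[(H3)] inertia at $p$ acts through the two fundamental characters of level $2$.
\end{enumerate}
Such a $\rb$ exists for every $p\ge 5$ (Lemma \ref{exists}), and we fix one. For a classical weight $\kappa$, let $p^c=\max(p,\mathrm{cond}\,\chi)$. We write $d(N,\kappa,h)$ for the multiplicity of the slope $h$ on the $\rb$-part of $S_k(\Gamma_0(Np^c),\chi)$. The $\rb$-part is defined by the operators $T_\ell$ with $\ell\nmid Np$.

\begin{theorem}\label{ThmTwo}
Let $\kappa=(k,\chi)$ and $\kappa'=(k',\chi')$ be classical weights with $k\ne k'$, and let $\delta>0$. There exist a squarefree $N$ and a slope $h\in(0,\delta)$ such that $d(N,\kappa,h)\ne d(N,\kappa',h)$.
\end{theorem}

Thus no congruence between two distinct weights forces their small $\rb$-slopes to agree in all levels.

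Theorem \ref{ThmDisc} concerns the whole eigencurve, while Theorem \ref{ThmTwo} concerns one residual representation. We do not prove that the multiplicities in two classical weights still differ after summing over all residual representations; see Section \ref{discussion}.

\subsection{History}
Wan \cite{Wan} showed that $M(n)$ may be taken quadratic in $n$, with coefficients depending on $p$ and $N$. Buzzard and Calegari \cite{BC} disproved the value $M(n)=n$ by an example with $p=59$, and Bergdall \cite{Ber} bounded the size of constant slope families from above. Buzzard and Gee \cite[\S3.1]{BG} state Coleman's theorem in both of the forms above, and record as open the problem of finding a quadratic bound independent of $p$ or of $N$. Corollary \ref{CorMain}(1) shows that the geometric form admits no bound independent of $N$, quadratic or otherwise. Theorem \ref{ThmTwo} shows the same for (\ref{GMst}) on the $\rb$-part.

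The halo was suggested by Coleman and Mazur \cite{CM}, and exhibited for $p=2$, $N=1$ by Buzzard and Kilford \cite{BK}. Liu, Wan and Xiao \cite{LWX} established it for definite quaternion algebras, and Diao and Yao \cite{DY} for modular forms, with a radius depending on the level. Wan, Xiao and Zhang \cite[Conjecture 2.5, Remark 2.7]{WXZ} proposed that $r=p^{-1/(p-1)}$ should serve in every level. Corollary \ref{CorMain}(2) disproves this, and shows that no other $r<1$ will serve. Theorem \ref{ThmTwo} with $\chi=\chi'\neq1$ shows that their Conjecture 1.1 on classical slopes fails on the $\rb$-part, for each conductor $p^c$ with $c\ge2$.

The situation is different when the residual representation is reducible and sufficiently generic at $p$. In that case both radii are independent of the level, by the work of Liu, Truong, Xiao and Zhao \cite{LTXZ} on the ghost conjecture, together with that of Ren \cite{Ren}.

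For general residual representations, Bao, Bergdall and Levin \cite{BBL} have recently shown that the number of modular points on each component of a crystalline deformation space is determined by counts in small weight. Our question is where these points lie, and we answer it by prescribing the global deformation space itself. Let $R\cong\Z_p[[x_1,x_2,x_3]]$ be the universal ring for deformations of $\rb|_{G_{\Q_p}}$ with cyclotomic determinant, and let $\m$ be its maximal ideal. Let $R_N$ be the corresponding global ring, with Steinberg conditions at the primes dividing $N$ (Section \ref{setup}). The results above are deduced from our main theorem.

\begin{theorem}\label{ThmMain}
Let $0\ne g\in\m$ and $n\ge1$. There exist a squarefree $N$ and an element $g'\equiv g\pmod{\m^n}$ such that restriction to $G_{\Q_p}$ induces an isomorphism
\begin{align*}
R/(g')\cong R_N.
\end{align*}
\end{theorem}

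The proof uses the auxiliary primes of Ramakrishna \cite{Ram}, and the method of Khare, Larsen and Ramakrishna \cite{KLR} in which errors at two such primes cancel. These methods have been used to prescribe a single $p$-adic point to high precision \cite{KLR,KR,FKP}. We apply them to the universal local deformation modulo $\m^n$. We then arrange that the global ring has exactly one relation, and choose that relation by means of one last prime.

\subsection{An Additional Result}
For trivial character, a given slope can be made to appear in any chosen subset of finitely many weights.

\begin{theorem}\label{ThmPattern}
Let $k_1,\dots,k_s\ge2$ be distinct integers congruent to $2$ modulo $p-1$. The following holds for all but finitely many rational $h\in(0,1)$. For every $I\subseteq\{1,\dots,s\}$ there is a squarefree $N$ such that a newform $f\in S_{k_i}(\Gamma_0(N))$ with residual representation $\rb$ and $v(a_p(f))=h$ exists if and only if $i\in I$.
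\end{theorem}

\subsection{Outline}
Section \ref{basic} states the results that we quote. In Section \ref{setup} we define the rings $R_N$ and identify their classical points. Section \ref{groups} describes the images of lifts of $\rb$ and supplies the auxiliary primes. We prove Theorem \ref{ThmMain} in Section \ref{main}, and the statements on slopes in Section \ref{slopes}. Section \ref{discussion} discusses what remains open.

\section{Basic Theory}\label{basic}

Let $\epsilon$ be the $p$-adic cyclotomic character. A \textit{lift} of $\rb$, or of a restriction of $\rb$, always means a continuous lift with determinant $\epsilon$. We write $G_v$ for a decomposition group at $v$, and $G_S$ for the Galois group of the maximal extension of $\Q$ unramified outside $S$.

\subsection{Galois Cohomology}
Let $\g=\mathrm{ad}^0\rb$ and $\g^*=\g(1)$. Both are absolutely irreducible. Local duality gives perfect pairings $\langle\ ,\ \rangle_v$ between $H^1(G_v,\g)$ and $H^1(G_v,\g^*)$. For a finite set $S$ containing $p$, $\infty$ and the ramified primes of $\rb$, let $\Sha^i_S$ denote the kernel of $H^i(G_S,\cdot)\to\bigoplus_{v\in S}H^i(G_v,\cdot)$. The group $\Sha^1_S$ can only shrink as $S$ grows.

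\begin{theorem}[Poitou--Tate]\label{PT}
The images of $H^1(G_S,\g)$ and $H^1(G_S,\g^*)$ in the sums of the local groups are exact annihilators under $\sum_{v\in S}\langle\ ,\ \rangle_v$. Moreover, $\Sha^2_S(\g)$ is dual to $\Sha^1_S(\g^*)$.
\end{theorem}

We refer to the orthogonality of the two images as \textit{reciprocity}.

\subsection{Local Deformation Rings}
By (H3), $\rb|_{G_p}$ is absolutely irreducible, and inertia has no invariants on $\g^*$. Hence $H^0(G_p,\g)=H^2(G_p,\g)=0$ and $\dim H^1(G_p,\g)=3$. This gives $R\cong\Z_p[[x_1,x_2,x_3]]$.

For a classical weight $\kappa$, let $\theta_\kappa$ be the square root of $\chi^{-1}\epsilon^{2-k}$ with trivial reduction. Let $X_\kappa$ be the set of points $x:R\to\overline\Z_p$ for which the associated representation has the form $V_x\otimes\theta_\kappa$, where $V_x$ is potentially crystalline with Hodge--Tate weights $0,k-1$ and inertial type $1\oplus\chi$. Let $a(x)$ be the trace of Frobenius on $D_{\mathrm{cris}}(V_x^\vee)$.

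\begin{theorem}[{\cite[\S\S2.5, 2.7 and Theorem 3.3.8]{KisP}}]\label{Kisin}
The set $X_\kappa$ is the set of $\overline\Z_p$-points over $\Z_p[\chi]$ of a $p$-torsion-free quotient $R^\kappa$ of $R\otimes\Z_p[\chi]$. If nonzero, $R^\kappa[1/p]$ is regular of pure dimension $1$. The function $a$ is given by an element of $R^\kappa[1/p]$.
\end{theorem}

For $\kappa=(2,1)$, Fontaine--Laffaille theory gives
\begin{align}
R^{(2,1)}=\Z_p[[a]].\label{flat}
\end{align}
Indeed, the module of a flat lift has a basis $e_1,e_2$, with $e_1$ spanning $\mathrm{Fil}^1$, $\varphi_1(e_1)=e_2$ and $\varphi(e_2)=-e_1+ae_2$. The element $a$ of the maximal ideal is arbitrary, and is uniquely determined by the lift.

We need the following case of a theorem of Buzzard and Gee only for Theorem \ref{ThmPattern}.

\begin{theorem}[\cite{BGred}]\label{BGthm}
Let $k\equiv2\pmod{p-1}$ and $0<v(a_p)<1$. The crystalline representation $V_{k,a_p}$, of determinant $\epsilon^{k-1}$, has reduction $\mathrm{ind}(\omega_2)\cong\rb|_{G_p}$. In particular, $v(a)$ takes every rational value in $(0,1)$ on $X_{(k,1)}$.
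\end{theorem}

\subsection{Modular Forms and Fredholm Series}
Let $\mathcal N(N,\kappa)$ be the set of normalized newforms of weight $k$, character $\chi$, level $N\cdot\mathrm{cond}\,\chi$ and residual representation $\rb$. For such an $f$, the restriction of $\rho_f\otimes\theta_\kappa$ to $G_p$ is a point $x\in X_\kappa$, and $a(x)=a_p(f)$ \cite{Saito}. Since $\rb$ is modular \cite{KW}, (H1) and (H3) allow us to apply Kisin's theorem on the Fontaine--Mazur conjecture.

\begin{theorem}[\cite{KisFM}, with \cite{Saito}]\label{FM}
Let $\rho$ be a finitely ramified lift of $\rb$ over $\overline\Z_p$ whose restriction to $G_p$ lies in $X_\kappa$. Then $\rho\cong\rho_f\otimes\theta_\kappa$ for a newform $f$ of weight $k$ and character $\chi$, whose level has $p$-part $\mathrm{cond}\,\chi$.
\end{theorem}

Slope $0$ does not occur on the $\rb$-part, since ordinary forms are reducible at $p$. Suppose that $0<h<1/2$. If $\chi=1$, a form new at $p$ has integral slope $(k-2)/2$, and $X^2-a_pX+p^{k-1}$ has a root of valuation $h$ exactly when $v(a_p)=h$. If $\chi\ne1$, every form is new at $p$. The theory of newforms therefore gives
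\begin{align}
d(N,\kappa,h)=\sum_{L\mid N}\sigma_0(N/L)\cdot\#\{f\in\mathcal N(L,\kappa): v(a_p(f))=h\},\label{oldnew}
\end{align}
in which $\sigma_0$ counts divisors.

Residual eigensystems are locally constant on the eigencurve \cite{CM,Buz}. Hence $U_p$ has a Fredholm series
\begin{align*}
F_N(w,T)\in1+T\,\Z_p[[w]][[T]]
\end{align*}
on the $\rb$-part of the overconvergent cusp forms of tame level $\Gamma_0(N)$, entire in $T$ over each closed subdisc. Its coefficients lie in $\Z_p[[w]]$ because they are analytic on $|w|<1$, defined over $\Q_p$, and bounded by $1$. A zero with $|T|=p^h$ is said to have slope $h$. By Coleman's classicality theorem \cite{ColC}, $F_N(w_\kappa,T)$ has exactly $d(N,\kappa,h)$ zeros of slope $h$ for each $h<1$.

\section{Setup for the Proof of Theorem \ref{ThmMain}}\label{setup}

\subsection{The Residual Representation}
\begin{lemma}\label{exists}
For every $p\ge5$ there is a $\rb$ satisfying (H1)--(H3).
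\end{lemma}
\begin{proof}
For integers $A,B$, the curve $E:y^2+xy=x^3+Ax+B$ has
\begin{align*}
c_4=1-48A,\qquad c_6=-1+72A-864B,\qquad \Delta\equiv A^2-B\pmod 4.
\end{align*}
Choose $A$, and the class of $B$ modulo $p$, so that $E$ has good supersingular reduction at $p$. By the Chinese remainder theorem we may also require $\Delta\equiv2\pmod4$, and $\ell\nmid c_6$ for each prime $\ell\neq p$ dividing $c_4$. Then $\gcd(c_4,\Delta)=1$, so $E$ is semistable, and $\rb=E[p]$ satisfies (H2) and (H3). Inertia at $2$ contributes an element of order $p$. An irreducible subgroup of $\GL_2(\F_p)$ with such an element contains $\SL_2(\F_p)$ \cite[Proposition 15]{Serre}, which gives (H1).
\end{proof}

\subsection{Auxiliary Primes}
Let $S_0$ consist of $p$, $\infty$ and the ramified primes of $\rb$. Put $\bar\gamma=\diag(2,1)\in\GL_2(\F_p)$.

\begin{definition}
A prime $q\notin S_0$ is \textit{nice} if $\rb(\Frob_q)$ is conjugate to $\bar\gamma$. In that case $q\equiv2\not\equiv\pm1\pmod p$.
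\end{definition}

We recall the local theory at a nice prime \cite{Ram,Tay}. Every lift $\rho$ of $\rb|_{G_q}$ over a ring $A$ is tame. In a suitable basis, Frobenius and a generator of tame inertia act by
\begin{align*}
\begin{pmatrix}q(1+e)^{-1}&0\\0&1+e\end{pmatrix},\qquad\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad e,y\in\m_A,\quad ey=0.
\end{align*}
We write $e_q(\rho):=e$, and call $\rho$ \textit{special} at $q$ if $e_q(\rho)=0$. Over the dual numbers, $e_q$ becomes a linear form on $H^1(G_q,\g)$. If $\pi\in\m_A$ satisfies $\pi\m_A=0$, and $c$ is a cocycle, then
\begin{align}
e_q\big((1+\pi c)\rho\big)=e_q(\rho)+\pi\,e_q(c).\label{additive}
\end{align}
The groups $H^1(G_q,\g)$ and $H^1(G_q,\g^*)$ have dimension $2$. Their unramified subspaces are lines which annihilate each other, and $e_q$ is nonzero on the unramified line.

\subsection{The Global Rings}
From now on $S$ is the union of $S_0$ and finitely many nice primes, and $N$ is the product of the primes of $S$ other than $p$. A lift of $\rb$ is \textit{of type $S$} if it is unramified outside $S$, is special at the nice primes of $S$, and sends inertia at each prime $\ell\ne p$ of $S_0$ into a conjugate of the upper unipotent group. There is no condition at $p$. Let $R_N$ be the universal deformation ring for lifts of type $S$.

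Each of these local conditions is formally smooth. At primes $\ell\ne p$ its tangent space has dimension $\dim H^0(G_\ell,\g)$ \cite{Ram,Tay}. Let $\Sel_S\subseteq H^1(G_S,\g)$ be the tangent space of $R_N$, and let $\Sel^*_S\subseteq H^1(G_S,\g^*)$ be the dual Selmer group. In the Greenberg--Wiles formula \cite[\S2.3]{DDT}, the place $p$ contributes $3$, the place $\infty$ contributes $-1$, and all other terms vanish. Thus
\begin{align}
\dim\Sel_S-\dim\Sel_S^*=2.\label{GW}
\end{align}
Since the local conditions are smooth, obstruction theory gives the following.

\begin{lemma}[\cite{Boc}]\label{present}
The ring $R_N$ is the quotient of a power series ring over $\Z_p$ in $\dim\Sel_S$ variables by an ideal with at most $\dim\Sel_S^*$ generators.
\end{lemma}

\begin{lemma}\label{points}
Suppose that $R_N=R/(g')$. Then $f\mapsto(\rho_f\otimes\theta_\kappa)|_{G_p}$ is a bijection from $\mathcal N(N,\kappa)$ to the set of zeros of $g'$ in $X_\kappa$.
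\end{lemma}
\begin{proof}
We use local-global compatibility away from $p$ \cite{Car}. Let $f\in\mathcal N(N,\kappa)$. At a prime dividing $N$, the lift $\rho_f\otimes\theta_\kappa$ is an extension of $\mu$ by $\mu\epsilon$ with $\mu$ unramified, and the determinant gives $\mu^2=1$. At a nice prime $\mu=1$, because $\{-2,-1\}\ne\{2,1\}$ in $\F_p$. So the lift is of type $S$ and defines a point of $R_N$. This point determines $f$.

Conversely, a zero of $g'$ in $X_\kappa$ is a lift of type $S$, and it arises from a newform $f$ by Theorem \ref{FM}. Inertia acts unipotently at each prime dividing $N$. It acts nontrivially at the primes of $S_0$, since it does so modulo $p$. It also acts nontrivially at each nice $q\in S$, since otherwise the two Frobenius eigenvalues would have ratio $q$, contrary to Deligne's bound. Hence the tame level of $f$ is $N$.
\end{proof}

\section{Group Structure}\label{groups}

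In this section $\rho$ is a finitely ramified lift of $\rb$ over an Artin local ring $A$ with residue field $\F_p$, and $\Gamma$ is its image. Let $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. As $p\ge5$, we have
\begin{align}
1+u+\dots+u^{p-1}=(u-1)^{p-1}=0\quad\text{on }\g.\label{norm}
\end{align}

\subsection{Choosing Primes}
\begin{lemma}\label{vanish}
We have $H^1(\GL_2(\F_p),\g)=0$, $H^1(\Gamma,\g^*)=0$ and $\g\not\cong\g^*$. Moreover, $\Gamma$ contains a lift $\gamma_0$ of $\bar\gamma$ with eigenvalue $1$.
\end{lemma}
\begin{proof}
The first group embeds in the invariants of the diagonal torus on $H^1(\langle u\rangle,\g)$. By (\ref{norm}) the latter is a line, on which the torus acts by the square of a root. This character is nontrivial for $p\ge5$.

The kernel of $\Gamma\to\GL_2(\F_p)$ is a $p$-group. By taking large $p$-power powers, we can therefore lift each diagonal matrix to an element of $\Gamma$ of order prime to $p$. Its eigenvalues are Teichm\"uller lifts. This gives $\gamma_0$, and also a scalar matrix lifting $2$. That scalar is central, and acts by $1$ on $\g$ and by $4\ne1$ on $\g^*$. The remaining claims follow.
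\end{proof}

For $\gamma\in\Gamma$ lifting $\bar\gamma$, let $\mathcal P_\gamma$ be the set of unramified primes $q$ with $\rho(\Frob_q)$ conjugate to $\gamma$ in $\Gamma$. These primes are nice, and they have positive density.

\begin{lemma}\label{cheb}
Let $c_1,\dots,c_r\in H^1(G_\Q,\g)$ be linearly independent modulo $H^1(\Gamma,\g)$, and let $\phi_1,\dots,\phi_s\in H^1(G_\Q,\g^*)$ be linearly independent. For $q\in\mathcal P_\gamma$ at which these classes are unramified, identify the unramified line of $H^1(G_q,\g^*)$ with $\F_p$, and form
\begin{align*}
\big((e_q(c_i))_i,\ (\phi_j|_{G_q})_j\big)\in\F_p^r\times\F_p^s.
\end{align*}
If $Y\subseteq\F_p^r\times\F_p^s$ is stable under scaling the second factor by $\F_p^\times$, then the primes for which this vector lies in $Y$ have relative density $|Y|/p^{r+s}$ in $\mathcal P_\gamma$.
\end{lemma}
\begin{proof}
Choose cocycles. Together with $\rho$ they define a homomorphism
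\begin{align*}
G_\Q\longrightarrow\big(\g^r\oplus(\g^*)^s\big)\rtimes\Gamma.
\end{align*}
Suppose that it is not surjective. Then the image of $\ker\rho$ is a proper submodule of $\g^r\oplus(\g^*)^s$. By Schur's lemma, a nontrivial linear combination of the $c_i$, or of the $\phi_j$, vanishes on $\ker\rho$. Its class is inflated from $\Gamma$, which contradicts the hypothesis or Lemma \ref{vanish}. So the homomorphism is surjective.

For $q\in\mathcal P_\gamma$, choose a Frobenius element $\sigma$ with $\rho(\sigma)=\gamma$. Up to scaling the second factor, our vector is the image of $\big((c_i(\sigma)),(\phi_j(\sigma))\big)$ in the $\bar\gamma$-coinvariants of $\g^r\oplus(\g^*)^s$. The Chebotarev density theorem completes the proof.
\end{proof}

\subsection{Lifts Which Are Universal at $p$}
The next argument is of a standard kind; compare \cite{Bos}.

\begin{lemma}\label{full}
Let $A=R/\m^n$ with $n\ge2$, and suppose that $\rho|_{G_p}$ is the universal deformation modulo $\m^n$. Let $\mathcal T\subseteq H^1(G_\Q,\g)$ be the space of classes obtained from $\rho$ through maps from $A$ to the dual numbers. Then $\mathcal T$ maps isomorphically onto $H^1(G_p,\g)$, and
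\begin{align*}
\Gamma\supseteq\SL_2(A),\qquad H^1(\Gamma,\g)=\mathcal T.
\end{align*}
\end{lemma}
\begin{proof}
The first claim is the universal property. Let $K_i$ be the kernel of $\SL_2(A)\to\SL_2(R/\m^i)$. Then $K_i/K_{i+1}=\g\otimes\m^i/\m^{i+1}$ for $1\le i<n$. Since $[\g,\g]=\g$, we have $[K_1,K_1]=K_2$.

The group $H=[\Gamma,\Gamma]$ maps onto $\SL_2(\F_p)$. The image of $H\cap K_1$ in $K_1/K_2$ is a submodule, so it equals $\g\otimes V$ for a subspace $V\subseteq\m/\m^2$. Suppose that $V$ is proper. Then $A$ has a quotient $A'$ of length $2$ such that the image of $H$ in $\SL_2(A')$ maps isomorphically onto $\SL_2(\F_p)$.

If $A'=\Z/p^2$ this is impossible, since by (\ref{norm}) every lift of $u$ has $p$th power $u^p\ne1$. If $A'=\F_p[\pi]/(\pi^2)$, the corresponding class in $\mathcal T$ is nonzero, and so by Lemma \ref{vanish} it is nonzero on $\ker\rb$. The image of $\Gamma$ then contains $1+\pi\g$, and so does the image of $H$. This is again a contradiction. Therefore $H\cap K_1$ maps onto the abelianization of the $p$-group $K_1$, and $H=\SL_2(A)$.

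The kernel of $\Gamma\to\GL_2(\F_p)$ is now the product of $K_1$ and a group of scalars. By Lemma \ref{vanish}, restriction gives an injection
\begin{align*}
H^1(\Gamma,\g)\hookrightarrow\mathrm{Hom}_\Gamma(K_1/K_2,\g)=\mathrm{Hom}(\m/\m^2,\F_p).
\end{align*}
Every cocycle vanishes at $u^p$ by (\ref{norm}), so the resulting linear form kills $p$. Hence $\dim H^1(\Gamma,\g)\le3=\dim\mathcal T$. Since $\mathcal T\subseteq H^1(\Gamma,\g)$, equality holds.
\end{proof}

\section{Main Theorem}\label{main}

\subsection{First Intermediate Theorem}
We begin by showing that a lift can be corrected arbitrarily at the places of $S$. One new prime suffices to make the correction, but it leaves an uncontrolled error $e_q$ at that prime. Following \cite{KLR}, we use two primes and make the errors cancel.

\begin{theorem}\label{cancel}
Suppose that $\Sha^1_S(\g)=0$. Let $\rho$ be a lift over an Artin ring $A$, unramified outside $S$, and let $\pi\in\m_A$ satisfy $\pi\m_A=0$. Let $z_v\in H^1(G_v,\g)$ be given for each $v\in S$. Then there exist a set $Q$ of at most two nice primes outside $S$, and a class $c\in H^1(G_{S\cup Q},\g)$, such that $c|_{G_v}=z_v$ for all $v\in S$ and $(1+\pi c)\rho$ is special at each prime of $Q$.
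\end{theorem}
\begin{proof}
For $\phi\in H^1(G_\Q,\g^*)$, put $\lambda(\phi)=\sum_{v\in S}\langle z_v,\phi\rangle_v$. If $\lambda$ vanishes on $H^1(G_S,\g^*)$, Theorem \ref{PT} gives $c$ with $Q=\emptyset$. Otherwise, choose a basis $\phi_0,\dots,\phi_s$ of $H^1(G_S,\g^*)$ with $\lambda(\phi_0)=1$ and $\lambda(\phi_j)=0$ for $j\ge1$. With $\gamma_0$ as in Lemma \ref{vanish}, define
\begin{align*}
\mathcal Q:=\{q\in\mathcal P_{\gamma_0}\setminus S:\ \phi_0|_{G_q}\ne0,\ \phi_j|_{G_q}=0\text{ for }j\ge1\}.
\end{align*}
This set has positive density by Lemma \ref{cheb}, and $e_q(\rho)=0$ for $q\in\mathcal Q$. We attach two global classes to each $q\in\mathcal Q$.

First, a class in $H^1(G_{S\cup\{q\}},\g^*)$ which is trivial at $q$ lies in the span of $\phi_1,\dots,\phi_s$, and is killed by $\lambda$. So on this group $\lambda$ equals $-\langle y,\cdot\rangle_q$ for some $y\in H^1(G_q,\g)$. Theorem \ref{PT} gives $c_q\in H^1(G_{S\cup\{q\}},\g)$ with
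\begin{align}
c_q|_{G_v}=z_v\quad(v\in S),\qquad\langle c_q,\phi_0\rangle_q=-1.\label{cq}
\end{align}
In particular $c_q$ is ramified at $q$.

Second, suppose that a class in $H^1(G_{S\cup\{q\}},\g)$ is trivial at all $v\in S$. Reciprocity with $\phi_0$ shows that it is unramified at $q$, so it lies in $\Sha^1_S(\g)=0$. Thus, on this group, $e_q$ factors through restriction to the places of $S$. Theorem \ref{PT} gives $\psi_q\in H^1(G_{S\cup\{q\}},\g^*)$ with
\begin{align}
\langle\,\cdot\,,\psi_q\rangle_q=e_q\quad\text{on }H^1(G_q,\g).\label{psiq}
\end{align}
Since $e_q$ is nonzero on the unramified line, $\psi_q$ is ramified at $q$.

For distinct $q,q'\in\mathcal Q$, define $\tau(q,q')\in\F_p$ by $\psi_q|_{G_{q'}}=\tau(q,q')\,\phi_0|_{G_{q'}}$. Reciprocity for $c_{q'}$ and $\psi_q$, together with (\ref{cq}) and (\ref{psiq}), gives
\begin{align}
e_q(c_{q'})=\tau(q,q')-\lambda(\psi_q).\label{recip}
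\end{align}

There is an $e\in\F_p$ for which $\mathcal Q_e:=\{q\in\mathcal Q:e_q(c_q)=e\}$ has upper relative density at least $1/p$ in $\mathcal Q$. Take distinct $q_1,\dots,q_r\in\mathcal Q_e$, with $r$ so large that $(1-p^{-2})^r<1/p$. Ramification at the $q_i$ shows that the $c_{q_i}$ are independent modulo $H^1(\Gamma,\g)$, and that $\phi_0,\dots,\phi_s,\psi_{q_1},\dots,\psi_{q_r}$ are independent. By Lemma \ref{cheb} and (\ref{recip}), the vector
\begin{align*}
\big(e_{q'}(c_{q_i}),\ e_{q_i}(c_{q'})\big)_{1\le i\le r}
\end{align*}
is equidistributed in $\F_p^{2r}$ as $q'$ runs over $\mathcal Q$. The primes $q'$ for which none of these $r$ pairs equals $(-e,-e)$ have relative density $(1-p^{-2})^r$. Hence there are distinct $q,q'\in\mathcal Q_e$ with
\begin{align*}
e_{q'}(c_q)=e_q(c_{q'})=-e.
\end{align*}
Take $Q=\{q,q'\}$ and $c=(c_q+c_{q'})/2$. Then $c|_{G_v}=z_v$ for $v\in S$, and $e_q(c)=e_{q'}(c)=0$. The theorem follows from (\ref{additive}).
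\end{proof}

\subsection{Second Intermediate Theorem}
\begin{theorem}\label{globalize}
For every $n\ge1$ there exist $S$ and a lift $\rho$ of type $S$ over $R/\m^n$ whose restriction to $G_p$ is the universal deformation modulo $\m^n$.
\end{theorem}
\begin{proof}
By Lemmas \ref{vanish} and \ref{cheb} applied to $\rb$, each nonzero class with coefficients in $\g$ or $\g^*$ is nontrivial at some nice prime. We may therefore begin with an $S$ for which $\Sha^1_S(\g)=\Sha^1_S(\g^*)=0$. Then $\Sha_S^2(\g)=0$, and all three groups remain zero when $S$ is enlarged.

Choose ideals $\m=I_0\supset I_1\supset\dots\supset I_l=\m^n$ with successive quotients of length $1$. We construct the lift over $R/I_j$ by induction, starting from $\rb$. Suppose that $\rho_j$ has been constructed and is of type $S$. At each $v\in S$ choose a local lift $\tilde\rho_v$ of $\rho_j|_{G_v}$ to $R/I_{j+1}$. We take it to be universal if $v=p$, and to satisfy the local condition otherwise, as we may by smoothness.

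The obstruction to lifting $\rho_j$ on $G_S$ is locally trivial, and hence zero. Let $\rho'$ be a lift, and let $\pi$ generate $I_j/I_{j+1}$. Write $\tilde\rho_v=(1+\pi z_v)\rho'|_{G_v}$, and apply Theorem \ref{cancel} to $\rho'$. The lift $\rho_{j+1}=(1+\pi c)\rho'$ is strictly equivalent to $\tilde\rho_v$ at each $v\in S$, and is of type $S\cup Q$.
\end{proof}

\subsection{Prescribing the Relation}
\begin{proof}[Proof of Theorem \ref{ThmMain}]
Increase $n$ so that $g\notin\m^n$. Put $A=R/\m^n$, and take $S$ and $\rho$ from Theorem \ref{globalize}. By Lemma \ref{full}, $\Sel_S$ contains the three-dimensional space $\mathcal T=H^1(\Gamma,\g)$. By (\ref{GW}) there is a nonzero $\phi\in\Sel^*_S$.

Let $q\notin S$ be a nice prime with $\phi|_{G_q}\ne0$. Suppose that $c\in H^1(G_{S\cup\{q\}},\g)$ satisfies the local conditions on $S$. Reciprocity gives $\langle c,\phi\rangle_q=0$, so $c$ is unramified at $q$. Thus allowing arbitrary ramification at $q$ does not enlarge $\Sel_S$, and
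\begin{align}
\Sel_{S\cup\{q\}}=\{c\in\Sel_S:e_q(c)=0\}.\label{drop}
\end{align}

If some $c\in\Sel_S$ lies outside $\mathcal T$, Lemma \ref{cheb} provides $q\in\mathcal P_{\gamma_0}\setminus S$ with $e_q(c)\ne0$ and $\phi|_{G_q}\ne0$. Then $\rho$ is of type $S\cup\{q\}$, and the Selmer group becomes smaller by (\ref{drop}). Repeating this step, we may assume that $\Sel_S=\mathcal T$.

Again take $0\ne\phi\in\Sel_S^*$. The group $\Gamma$ contains $\SL_2(A)$ and an element of determinant $2$. It therefore contains
\begin{align*}
\gamma:=\diag\big(2(1+g)^{-1},\,1+g\big).
\end{align*}
Choose $q\in\mathcal P_\gamma\setminus S$ with $\phi|_{G_q}\ne0$. Then $e_q(\rho)=g$ in $A$. Let $N$ be the level attached to $S\cup\{q\}$, and let $R'$ be defined in the same way as $R_N$, but with no condition at $q$.

We have seen that the tangent space of $R'$ is $\Sel_S=\mathcal T$. It injects into $H^1(G_p,\g)$, so $R\to R'$ is surjective. Let $g'\in R$ lift the invariant $e_q$ of the universal representation over $R'$, so that $R_N=R'/(g')$. The lift $\rho$ defines a map $R'\to A$ whose composite with $R\to R'$ is the natural projection. Hence $\ker(R\to R')\subseteq\m^n$ and $g'\equiv g\pmod{\m^n}$. Writing $R_N=R/J$, we obtain
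\begin{align}
(g')\subseteq J\subseteq(g')+\m^n.\label{sandwich}
\end{align}

We claim that $J$ is principal. By (\ref{drop}), $\Sel_{S\cup\{q\}}$ has dimension $3$ or $2$. In the first case $R\to R_N$ is a minimal presentation, which has at most one relation by (\ref{GW}) and Lemma \ref{present}. In the second case the same results show that $R_N$ is a power series ring in two variables, so $J$ is a prime of height $1$ in the regular local ring $R$. This proves the claim.

Write $J=(f)$ and $g'=bf$. If $b\in\m$, then (\ref{sandwich}) gives $g'\in\m g'+\m^n$, and so $g'\in\m^n$. This contradicts our choice of $n$. Therefore $b$ is a unit, and $J=(g')$.
\end{proof}

\section{Proofs of the Slope Theorems}\label{slopes}

\subsection{Prescribing a Slope}
An element of $\m^n$ is small only away from the boundary of the deformation space. We first show that, with finitely many exceptions, the points of a given slope stay away from that boundary.

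\begin{lemma}\label{interior}
Let $\kappa$ be a classical weight.
\begin{enumerate}
\item There is a finite set $\mathcal E_\kappa\subset\Q$ with the following property. For each $h\notin\mathcal E_\kappa$ there is an $\eta>0$ such that $v(y(x))\ge\eta$ whenever $y\in\m$, $x\in X_\kappa$ and $v(a(x))=h$.
\item For each $x\in X_\kappa$, some element of $R$ vanishes at $x$ and has only finitely many zeros in $X_\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $R^\kappa\ne0$. Since $R^\kappa/p$ has dimension $1$, there is a $t\in\m$ such that $R^\kappa$ is finite over $\Z_p[[t]]$. For (2), evaluate at $t$ the minimal polynomial of $t(x)$ over $\Q_p$.

For (1), the element $a$ satisfies a monic equation $\sum_ib_i(t)a^i=0$ with $b_i\in\Z_p[[t]][1/p]$. If $b_i\ne0$, Weierstrass preparation shows that $v(b_i(\xi))$ tends to an integer $\mu_i$ as $v(\xi)\to0^+$. Let $\mathcal E_\kappa$ be the set of $h$ for which two of the numbers $\mu_i+ih$ coincide.

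Suppose that $v(a(x))=h\notin\mathcal E_\kappa$. If $v(t(x))$ were sufficiently small, the nonzero terms of the equation would have distinct valuations, which is impossible. So $v(t(x))$ is bounded below by a positive constant depending only on $\kappa$ and $h$. The claim follows because a power of $\m$ maps into $(p,t)R^\kappa$.
\end{proof}

\begin{theorem}\label{prescribe}
Let $\kappa_i=(k_i,\chi_i)$, $1\le i\le s$, be classical weights with distinct $k_i$, and let $I\subseteq\{1,\dots,s\}$. Suppose that $h\in\Q$ is a value of $v(a)$ on $X_{\kappa_i}$ for each $i\in I$, and that $h\notin\mathcal E_{\kappa_i}$ for each $i\notin I$. Then there is a squarefree $N$ such that $\mathcal N(N,\kappa_i)$ contains a form with $v(a_p)=h$ if and only if $i\in I$.
\end{theorem}
\begin{proof}
For $i\in I$, choose $x_i\in X_{\kappa_i}$ with $v(a(x_i))=h$, and let $g_i\in R$ be given by Lemma \ref{interior}(2). For $i\notin I$, put $g_i=1$.

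Let $J_i$ be the kernel of $R\to R^{\kappa_i}$. At a maximal ideal of $R[1/p]$ containing $J_i$, the two Hodge--Tate weights differ by $k_i-1$. So the ideals $J_i[1/p]$ are pairwise comaximal. By the Chinese remainder theorem there are $m\ge1$ and $0\neq g\in\m$ with
\begin{align*}
g\equiv p^mg_i\pmod{J_i}\qquad(1\le i\le s).
\end{align*}
We show that, for large $n$, every $g'\equiv g\pmod{\m^n}$ has a zero in $X_{\kappa_i}$ with $v(a)=h$ exactly when $i\in I$.

Let $i\notin I$. At a point $x\in X_{\kappa_i}$ with $v(a(x))=h$, we have $g(x)=p^m$, while Lemma \ref{interior}(1) gives $v(g'(x)-g(x))\ge n\eta$. So $g'(x)\ne0$ once $n\eta>m$.

Let $i\in I$. The rigid curve attached to $R^{\kappa_i}$ is smooth. Over a finite extension of $\Q_p$, the point $x_i$ therefore has a neighborhood $D_i$ which is a closed disc and on which $v(a)=h$. The function $g$ vanishes at $x_i$, but not identically on $D_i$. The generators of $\m$ have supremum norm less than $1$ on the affinoid $D_i$. Hence $\|g'-g\|_{D_i}<\|g\|_{D_i}$ for large $n$. Then $g$ and $g'$ have the same Weierstrass degree on $D_i$, and $g'$ has a zero there.

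Theorem \ref{ThmMain} and Lemma \ref{points} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPattern}]
Take $h\in(0,1)$ outside the union of the sets $\mathcal E_{(k_i,1)}$, and combine Theorems \ref{BGthm} and \ref{prescribe}.
\end{proof}

\subsection{Small Slopes}
To treat all characters, we need infinitely many slopes on at least one of two given curves $X_\kappa$. We obtain them from weight $2$ through the Fredholm series.

\begin{lemma}\label{small}
Let $\kappa,\kappa'$ be classical weights with $k\ne k'$. On at least one of $X_\kappa$ and $X_{\kappa'}$, the function $v(a)$ takes arbitrarily small positive values.
\end{lemma}
\begin{proof}
The points $w_\kappa$ and $w_{\kappa'}$ are not conjugate over $\Q_p$, since $\log(1+w_\kappa)=(k-2)\log(1+p)$. Let $\mathcal C$ be the compact set of $c\in\Z_p[[w]]$ with $v(c(0))=1$. A series vanishing at both points is divisible by the product of their minimal polynomials, so its constant term is divisible by $p^2$. No element of $\mathcal C$ has this property. By compactness there is a constant $B>0$ such that
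\begin{align}
\min\{v(c(w_\kappa)),\,v(c(w_{\kappa'}))\}\le B\qquad\text{for all }c\in\mathcal C.\label{compact}
\end{align}

Let $b>\max(2,2B)$ be an integer. Lift the element $a$ of (\ref{flat}) to $\tilde a\in\m$, and apply Theorem \ref{ThmMain} with $g=\tilde a^b-p$ and $n=b+1$. The image of $g'$ in $\Z_p[[a]]$ is a unit times an Eisenstein polynomial of degree $b$. By Lemma \ref{points}, $\mathcal N(N,(2,1))$ consists of exactly $b$ forms, each with $v(a_p)=1/b$.

Let $\beta$ be the Dirichlet inverse of $\sigma_0$, and define
\begin{align*}
P(w,T):=\prod_{L\mid N}F_L(w,T)^{\beta(N/L)}=\sum_{i\ge0}c_i(w)T^i,\qquad c_i\in\Z_p[[w]].
\end{align*}
At a classical weight $\nu$, this is a quotient of entire functions. By (\ref{oldnew}) and classicality, it has no pole in $|T|<p^{1/2}$, and its zeros of slope $h<1/2$ are counted by the forms in $\mathcal N(N,\nu)$ with $v(a_p)=h$.

At $w=0$ there are exactly $b$ such zeros, all of slope $1/b$. The Newton polygon gives $v(c_b(0))=1$, so $c_b\in\mathcal C$. By (\ref{compact}), $v(c_b(w_\nu))\le B$ for some $\nu\in\{\kappa,\kappa'\}$. Then $P(w_\nu,T)$ has a zero of slope at most $B/b<1/2$, and so $X_\nu$ has a point with $0<v(a)\le B/b$. One of the two weights occurs for infinitely many $b$.
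\end{proof}

\subsection{Completing the Proofs}
\begin{proof}[Proof of Theorem \ref{ThmTwo}]
We may assume that $\delta\le1/2$. By Lemma \ref{small} and symmetry, we may also assume that $v(a)$ takes infinitely many values in $(0,\delta)$ on $X_\kappa$. Choose such a value $h\notin\mathcal E_{\kappa'}$. Theorem \ref{prescribe} gives a squarefree $N$ for which $v(a_p)=h$ occurs in $\mathcal N(N,\kappa)$ but not in $\mathcal N(N,\kappa')$. Inverting (\ref{oldnew}), we find that $d(L,\kappa,h)\ne d(L,\kappa',h)$ for some $L\mid N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDisc}]
We may again assume that $\delta\le1/2$. Let $\kappa=(k,\chi)$ lie in $D$. For large $m$, so does $\kappa'=(k+(p-1)p^m,\chi)$. Take $N$ and $h$ from Theorem \ref{ThmTwo}.

Suppose that only finitely many slopes in $(0,\delta)$ occur above $D$. Choose rational numbers $0<s_1<h<s_2<\delta$ such that $h$ is the only one of these slopes in $[s_1,s_2]$. Then $F_N$ has no zero on the affinoid $D\times\{|T|=p^{s_i}\}$, and is a unit there. After extending scalars, the reduction of this affinoid is $\mathbb A^1\times\mathbb G_m$, whose units are constant multiples of powers of the second coordinate. Hence
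\begin{align*}
F_N=C_i\,T^{j_i}(1+E_i)
\end{align*}
on this affinoid, with $C_i$ a nonzero constant and $\|E_i\|<1$. For every $w\in D$, the series $F_N(w,T)$ therefore has exactly $j_i$ zeros of slope less than $s_i$. It follows that $d(N,\kappa,h)=j_2-j_1=d(N,\kappa',h)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorMain}]
For (1), apply Theorem \ref{ThmDisc} to the disc $|w|\le p^{-m}$. Only finitely many slopes below $\delta$ occur at $w=0$. So some point above this disc has a slope less than $\delta$ which does not occur at $w=0$, and no family of constant slope through it can cover the disc.

For (2), choose $\chi$ with $|w_{(2,\chi)}|>r$, and a disc $D$ about $w_{(2,\chi)}$ on which $v(w)$ is constant. Formula (\ref{halo}) would allow only finitely many slopes below $1$ above $D$, contrary to Theorem \ref{ThmDisc}.
\end{proof}

\section{Discussion}\label{discussion}

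The curves $X_\kappa$ for different $k$ are disjoint, however close the weights may be. A single equation can therefore behave independently on any finite number of them, and Theorem \ref{ThmMain} realizes that equation globally to any precision. Slopes can still be rigid if $v(a)$ is constant on each component of $X_\kappa$, as happens in the generic reducible case \cite{LTXZ,BBL}. Under (H3) this constancy fails.

We have not disproved the level-independent version of (\ref{GMst}) for the full spaces $S_k(\Gamma_0(Np))$, or \cite[Conjecture 1.1]{WXZ} for the full classical spaces. Our levels carry many other residual representations, and their multiplicities might compensate for those of $\rb$ at every classical weight. Theorem \ref{ThmDisc} shows that no such compensation can hold throughout a disc.

Our argument gives no useful upper bound for $N$. It would be interesting to know how quickly the two radii deteriorate as $N$ grows. We also do not address whether $M(n)$ can be taken independent of $p$, or linear in $n$, when $N$ is fixed.

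\end{document}
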